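\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,esint}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\bn}{\mathbf n}
\newcommand{\dH}{\,d\mathcal H^{n-1}}
\DeclareMathOperator{\dv}{div}

\title[Sharp gap bounds for higher integrability]{Sharp gap bounds for the higher integrability of vectorial minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}
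\subjclass[2020]{49N60, 35J47, 35J70}
\keywords{Regularity, vectorial integrals, $(p,q)$-growth}

\begin{document}

\begin{abstract}
We determine when minimizers of autonomous, convex, vectorial integrals with $(p,q)$-growth in dimension $n$ belong to $W^{1,q}_{\loc}$. For $p>2-2/n$ this is guaranteed if and only if $(n-2)q\le np$. In particular, no gap bound is needed in the plane. For smaller $p$ the threshold is $1/p-1/q=1/(n-1)$, the limiting case being left open. No upper bound on the second derivatives of the integrand is assumed. The proof rests on an interpolation estimate for the stress, which improves itself when applied along suitable spheres.
\end{abstract}

\maketitle

\section{Introduction}
We study the first step in the regularity theory of functionals
\begin{equation}\label{func}
W^{1,1}_{\loc}(\Omega,\R^N)\ni w\mapsto \mathcal F(w,\Omega):=\int_\Omega F(Dw)\,dx .
\end{equation}
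Here $\Omega\subset\R^n$ is open, $n\ge2$, $N\ge1$, and $F\colon\R^{N\times n}\to[0,\infty)$ is convex.

\begin{definition}
A map $u\in W^{1,1}_{\loc}(\Omega,\R^N)$ is a (local) minimizer of $\mathcal F$ if $F(Du)\in L^1_{\loc}(\Omega)$ and $\mathcal F(u,U)\le\mathcal F(u+\varphi,U)$ for all open sets $U\Subset\Omega$ and all $\varphi\in W^{1,1}_0(U,\R^N)$.
\end{definition}

The integrand has $(p,q)$-growth in the sense of Marcellini \cite{M1,M2}, that is, $|z|^p\lesssim F(z)\lesssim|z|^q+1$ with $1<p\le q$. Finite energy only gives $Du\in L^p_{\loc}$, while the equation is naturally set in $W^{1,q}$. The basic problem is therefore to decide for which exponents
\begin{equation}\label{question}
\text{every minimizer belongs to } W^{1,q}_{\loc}(\Omega,\R^N).
\end{equation}
For general vectorial integrands one cannot hope for Lipschitz continuity, which fails already for $p=q=2$ when $n\geq3$ \cite{SY}. Some bound on the gap $q/p$ is needed in general, by the examples in \cite{Gia,Ho,M2}.

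The known sufficient conditions for \eqref{question} are as follows. Suppose first that $p\geq 2$ and
\begin{equation}\label{hess}
(1+|z|^2)^{(p-2)/2}\,\mathrm{Id}\lesssim\partial^2F(z)\lesssim(1+|z|^2)^{(q-2)/2}\,\mathrm{Id}.
\end{equation}
Esposito, Leonetti \& Mingione \cite{ELM1} obtained \eqref{question} for $q/p<1+2/n$. Sch\"affner \cite{S1} improved this to $q/p<1+2/(n-1)$ for $n\ge3$. In the plane, Bildhauer \& Fuchs \cite{BF} proved full regularity for $q<2p$, and Sch\"affner \cite{S2} asks for a method giving better higher integrability results for planar systems. Without the upper bound in \eqref{hess}, Carozza, Kristensen \& Passarelli di Napoli \cite{CKP2} reached $q/p<1+1/(n-1)$. De Filippis, Koch \& Kristensen \cite{DKK} obtained higher differentiability for $2\le p\le q$ and $(n-3)q<(n-1)p$, but under an additional structure condition, essentially $|\partial^2F|\lesssim 1+|\partial F|^{(q-2)/(q-1)}$. In contrast with the nonautonomous case \cite{ELM2}, none of these bounds was matched by a counterexample.

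A different way to enlarge the gap is to assume something on the minimizer. For bounded minimizers and $p\geq2$, the bound $q<p+1$ is sufficient, and so is $q<p+2$ under \eqref{hess}; see \cite{CKP1}. De Filippis \& Mingione \cite{DM} showed that H\"older continuity does better. In the autonomous case, and for $p\ge2$, they prove that $C^{0,\gamma}$-minimizers are $W^{1,q}$-regular when
\begin{equation}\label{dm}
q<p+\frac{\min\{1,2\gamma\}}{1-\gamma},\qquad\text{or}\qquad q<p+\frac{2\gamma}{1-\gamma}\ \ \text{under \eqref{hess}}.
\end{equation}
Their interpolative principle is our starting point. We show that it can be applied with no a priori assumption on the minimizer, and that it then leads to the optimal range in \eqref{question}.

\subsection{Statements of the results}
Let $\mu\in[0,1]$, $0<\nu\le1\le L$, and $H(z):=\mu^2+|z|^2$. We assume that $F\in C^1(\R^{N\times n})$ and that, for all $z,z_1,z_2$,
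\begin{equation}\label{ass}
\begin{cases}
\ \nu H(z)^{p/2}\le F(z)\le LH(z)^{q/2}+LH(z)^{p/2},\\[3pt]
\ \nu(\mu^2+|z_1|^2+|z_2|^2)^{\frac{p-2}2}|z_1-z_2|^2\le(\partial F(z_1)-\partial F(z_2))\cdot(z_1-z_2).
\end{cases}
\end{equation}
No second derivatives are involved, and $F$ need not be doubling. We set $V(z):=H(z)^{(p-2)/4}z$.

\begin{theorem}\label{t1}
Let $u$ be a minimizer of \eqref{func}, under assumptions \eqref{ass} with $1<p\le q<\infty$ and
\begin{equation}\label{gap}
(n-2)q\le np,\qquad \frac1p-\frac1q<\frac1{n-1}.
\end{equation}
Then $V(Du)\in W^{1,2}_{\loc}(\Omega,\R^{N\times n})$ and $u\in W^{1,q}_{\loc}(\Omega,\R^N)$. For concentric balls $B_\varrho\Subset B_r\Subset\Omega$ with $r\le1$,
\begin{equation}\label{est}
\|DV(Du)\|_{L^2(B_\varrho)}+\|Du\|_{L^q(B_\varrho)}\le\frac{c}{(r-\varrho)^{\kappa}}\big(\mathcal F(u,B_r)+1\big)^{\kappa},
\end{equation}
where $c\equiv c(n,N,p,q,\nu,L)$ and $\kappa\equiv\kappa(n,p,q)$.
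\end{theorem}

Both inequalities in \eqref{gap} are void for $n=2$. For $p>2-2/n$ the first implies the second. Neither can be relaxed beyond its limiting case.

\begin{theorem}\label{t2}
Let $n\ge3$ and $1<p\le q<\infty$.
\begin{enumerate}
\item[(i)] Let $N=n^3$ and $0<a<(n-2)/p$. There is $F\in C^\infty(\R^{N\times n})$, with $F(z)\approx(1+|z|^2)^{p/2}$ and $\partial^2F(z)\approx(1+|z|^2)^{(p-2)/2}\,\mathrm{Id}$, such that
\begin{equation}\label{example}
u(x)=\frac{x\otimes x\otimes x}{|x|^{2+a}}
\end{equation}
is a minimizer in $B_1$. If $(n-2)q>np$, then $a$ can be chosen so that $Du\notin L^q_{\loc}(B_1)$.
\item[(ii)] If $p\le2$ and $1/p-1/q>1/(n-1)$, there is an integrand satisfying \eqref{ass}, with $N=1$, which has a minimizer outside $W^{1,q}_{\loc}$.
\end{enumerate}
\end{theorem}

Part (ii) is Marcellini's example \cite{M2}, modified as in \cite{Ho}; we include the verification. Part (i) is in the tradition of \v Sver\'ak \& Yan \cite{SY}, whose rates of blow-up do not reach the exponent needed here. The two theorems immediately give

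\begin{corollary}\label{c1}
Let $n\ge2$ and $2-2/n<p\le q<\infty$. Property \eqref{question} holds for every $N$ and every integrand satisfying \eqref{ass} if and only if $(n-2)q\le np$. The same characterization holds if only smooth integrands satisfying also \eqref{hess} are considered.
\end{corollary}

\begin{remark}
When $p\le2-2/n$, Theorems \ref{t1} and \ref{t2} identify the threshold under \eqref{ass} as $1/p-1/q=1/(n-1)$. We do not decide this limiting case. For such $p$ we also make no claim of optimality within the smaller class \eqref{hess}.
\end{remark}

By Sobolev embedding, Theorem \ref{t1} gives $u\in C^{0,1-(n-2)/p}_{\loc}$ when $n\geq3$ and $p>n-2$. In the plane it gives $Du\in L^s_{\loc}$ for every $s<\infty$, whatever the gap. If H\"older continuity is known in advance, the same proof improves both bounds in \eqref{dm}, without \eqref{hess}. We write $\bar p:=\min\{p,2\}$, and $C^{0,0}$ stands for $L^\infty$.

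\begin{theorem}\label{t3}
Let $u\in C^{0,\gamma}_{\loc}(\Omega,\R^N)$, $0\le\gamma<1$, be a minimizer of \eqref{func}, under assumptions \eqref{ass} and
\begin{equation}\label{gaph}
1<p\le q<p+\frac{2+(1-\gamma)\bar p}{(1-\gamma)(2-\gamma)}.
\end{equation}
Then $V(Du)\in W^{1,2}_{\loc}$, and $Du\in L^s_{\loc}$ for all $s<p+2/(1-\gamma)$, in particular for $s=q$. For $p\ge2$ the upper bound in \eqref{gaph} is $p+2/(1-\gamma)$.
\end{theorem}

\subsection{Novelties and techniques}
Let $\sigma=\partial F(Du)$ be the stress and let $\tau_\xi$ be the finite difference operator. We estimate the full monotonicity quantity
\[
\cQ_\xi:=\tau_\xi\sigma\cdot\tau_\xi Du ,
\]
and not only its lower bound $|\tau_\xi V(Du)|^2$. Suppose that $\int\cQ_\xi\,dx\lesssim|\xi|^b$ for some $b<2$. We improve $b$ by combining three facts.

First, along most spheres $u$ behaves as a H\"older continuous map with exponent $1-(n-1-b)/p$, which may be negative. This replaces the a priori assumption of \cite{DM}. The selection of good spheres comes from \cite{FM,BS,HS,S1}.

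Second, convexity alone implies that the stress cannot be large at a point unless $\cQ_\xi$ is large there, or the averages of $Du$ around that point are large. Optimizing over the radius of the average, in the manner of Hedberg \cite{He}, improves the integrability $\sigma\in L^{q'}$ found by duality in \cite{CKP2,CKP3}. This is the main new point. It substitutes for the differentiability of the stress, which is available in \cite{DKK} but not under \eqref{ass}.

Third, the integral of $\cQ_\xi$ over a ball is bounded by a boundary flux which does not see affine maps. The two previous facts then show that this flux is of higher order than $|\xi|^b$. Under \eqref{gap} the gain never degenerates, and $b=2$ is reached in finitely many steps. We work on the minimizer itself, so that no approximating functionals are needed.

For Theorem \ref{t2}(i) we prescribe the stress along a homogeneous map and then extend the integrand convexly, as in \cite{SY,MS}; see also \cite{Gh}. Using two divergence free fields leaves a free parameter, which allows us to reach every $a<(n-2)/p$.

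\section{Preliminaries}
\subsection{Notation}
The letters $c\ge1$ and $\kappa\ge1$ denote constants that may change from line to line. The first depends on $n,N,p,q,\nu,L$ and the second on $n,p,q$; in the proof of Theorem \ref{t3} both also depend on $\gamma$. Balls are centred at the origin unless a centre is indicated, $\bn$ is their outer unit normal, $(w)_B$ is the average of $w$ on $B$, and $q'=q/(q-1)$. We write $\tau_\xi w(x):=w(x+\xi)-w(x)$. We fix a smooth, nonnegative, radial mollifier $\varphi_\rho$ supported in $B_\rho$, and put $u_\rho:=u*\varphi_\rho$. The distance of $u$ from affine maps is measured by
\[
\omega_\rho(x):=\inf_{P\ \mathrm{affine}}\ \fint_{B_\rho(x)}|u-P|\,dy .
\]
Mollification preserves affine maps. Therefore $|u_\rho(x)-u_{\rho/2}(x)|\le c\,\omega_\rho(x)$, and for almost every $x$
\begin{equation}\label{moll}
|u(x)-u_h(x)|\le c\sum_{j\ge0}\omega_{2^{-j}h}(x),\qquad \sup_{B_{2h}(x)}|D^2u_h|\le \frac{c\,\omega_{3h}(x)}{h^{2}} .
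\end{equation}

\subsection{Convexity and interpolation inequalities}
We shall use the standard equivalences
\begin{equation}\label{V}
|V(z_1)-V(z_2)|^2\approx(\mu^2+|z_1|^2+|z_2|^2)^{\frac{p-2}2}|z_1-z_2|^2,\qquad 1+|V(z)|^2\approx1+|z|^p .
\end{equation}

\begin{lemma}\label{l1}
Assume \eqref{ass}. Let $\sigma_i=\partial F(z_i)$ and $\cB(z_1,z_2):=F(z_2)-F(z_1)-\sigma_1\cdot(z_2-z_1)$. Then
\begin{gather}
c^{-1}|V(z_1)-V(z_2)|^2\le\cB(z_1,z_2)\le(\sigma_1-\sigma_2)\cdot(z_1-z_2),\label{b1}\\
|\sigma_1|^{q'}\le c\,(\sigma_1\cdot z_1+1),\qquad |\sigma_1|^{q'}\le c\,\big(\cB(z_1,z_2)+|z_2|^q+1\big).\label{b2}
\end{gather}
If $p\ge2$, then also
\begin{equation}\label{b3}
|\sigma_1||z_1-z_2|\le c\,(1+|\sigma_1|)^{\frac{q-p/2}{q-1}}|V(z_1)-V(z_2)| .
\end{equation}
\end{lemma}

\begin{proof}
The first inequality in \eqref{b1} follows by integrating $\eqref{ass}_2$ along the segment $[z_1,z_2]$. The second holds because its right-hand side equals $\cB(z_1,z_2)+\cB(z_2,z_1)$. By convexity and $\eqref{ass}_1$,
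\[
c^{-1}|\sigma_1|^{q'}-c\le\sup_z\,\{\sigma_1\cdot z-F(z)\}=\sigma_1\cdot z_1-F(z_1)=\cB(z_1,z_2)+\sigma_1\cdot z_2-F(z_2).
\]
Since $F\ge0$, this and Young's inequality give \eqref{b2}. Convexity and $\eqref{ass}_1$ also give $|\sigma_1|\le cH(z_1)^{(p-1)/2}+cH(z_1)^{(q-1)/2}$. Distinguishing $H(z_1)\le1$ from $H(z_1)>1$, we deduce for $p\geq2$ that $|\sigma_1|\le c(1+|\sigma_1|)^{(q-p/2)/(q-1)}H(z_1)^{(p-2)/4}$. Now \eqref{b3} follows from \eqref{V}.
\end{proof}

If $\vartheta:=(n-1)(1/p-1/q)<1$, the Gagliardo--Nirenberg inequality on spheres of radius $r\geq1$ reads
\begin{equation}\label{GN}
\|w\|_{L^q(\partial B_r)}\le c\,\|w\|_{L^p(\partial B_r)}^{1-\vartheta}\|w\|_{W^{1,p}(\partial B_r)}^{\vartheta}.
\end{equation}
Finally, we recall \cite[Lemma 6.1]{Giu}.

\begin{lemma}\label{iter}
Let $Y\colon[R,R+1]\to[0,\infty)$ be bounded, and assume that $Y(r_1)\le Y(r_2)/2+A(r_2-r_1)^{-\kappa}$ whenever $R\le r_1<r_2\le R+1$. Then $Y(R)\le c(\kappa)A$.
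\end{lemma}

\section{Proof of Theorems \ref{t1} and \ref{t3}}
The two proofs run in parallel through Steps 1--7 and are completed in Steps 8 and 9. We refer to the setting of Theorem \ref{t1} as case I, and to that of Theorem \ref{t3} as case II.

\subsection{Step 1: Choice of parameters}
For $b\in[0,2]$ define
\begin{equation}\label{defa}
a\equiv a(b):=\max\Big\{\frac{n-1-b}{p},\frac1q\Big\}\ \ \text{in case I},\qquad a:=1-\gamma\ \ \text{in case II},
\end{equation}
and
\begin{equation}\label{defeps}
\theta:=\frac{b+a\bar p}{b+a\bar p+a(q-p)}\in(0,1],\qquad \eps\equiv\eps(b):=1-(1-\theta)(a+b)\le1 .
\end{equation}
We claim that $\eps(b)>0$ for every $b\in[0,2]$. This is equivalent to
\begin{equation}\label{cond}
a(q-p)(a+b-1)<b+a\bar p ,
\end{equation}
which is obvious when $a+b\le1$.

In case II both sides of \eqref{cond} are affine in $b$. The inequality holds at $b=0$ because $a\le1$, and at $b=2$ it is \eqref{gaph}.

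Consider case I, with $a+b>1$. If $a=1/q$, then $a(q-p)<1$ and \eqref{cond} follows. Otherwise
\[
b=n-1-ap,\qquad 0<a\le\frac{n-1}p,\qquad 0<a+b-1=n-2-a(p-1),
\]
so that $n\ge3$. By \eqref{gap}, $q-p\le2p/(n-2)$.

When $p\le2$, \eqref{cond} reads $(q-p)f(a)<n-1$, where $f(a):=a(n-2-a(p-1))$. If $p\le2-2/n$, then $f$ is increasing on $[0,(n-1)/p]$, and at the right endpoint the required inequality is $(q-p)(n-1)<pq$. This is the second condition in \eqref{gap}. If $2-2/n<p\le2$, then
\[
(q-p)f(a)\le\frac{2p}{n-2}\cdot\frac{(n-2)^2}{4(p-1)}=\frac{p(n-2)}{2(p-1)}<n-1 .
\]

When $p>2$, we use $a(q-p)\le2+2(1-b)/(n-2)$. It is then enough to check that
\[
\frac{2(1-b)(a+b-1)}{n-2}<2-b .
\]
This is clear for $1\le b\le2$. For $b<1$ we have $a+b-1\le(n-1-b)/2+b-1\le(n-2)/2$, so the left-hand side is at most $1-b$. The claim is proved.

By continuity, $\eps_0:=\min_{[0,2]}\eps>0$. We put $R_0:=5\lceil4/\eps_0\rceil+6$. The hypotheses are invariant under the transformations $u\mapsto(u(x_0+s\,\cdot)-\mathrm{const})/s$. We may therefore assume for now that $B_{R_0}\Subset\Omega$ and $(u)_{B_{R_0}}=0$. We set
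\[
\cM:=1+\|u\|_{W^{1,p}(B_{R_0})},
\]
adding $\|u\|_{C^{0,\gamma}(B_{R_0})}$ in case II. As before, $\sigma=\partial F(Du)$ and $\cQ_\xi=\tau_\xi\sigma\cdot\tau_\xi Du\ge0$.

\subsection{Step 2: The stress and the flux inequality}
We prove that
\begin{equation}\label{stress}
\int_{B_{R_0-1}}|\sigma|^{q'}dx\le c\cM^q,\qquad \dv\sigma=0\ \text{ in }B_{R_0-1},
\end{equation}
and that, for every $|\xi|\le2$ and almost every $r<R_0-3$,
\begin{equation}\label{flux}
\int_{B_r}\cQ_\xi\,dx\le\int_{\partial B_r}(\tau_\xi\sigma\,\bn)\cdot\tau_\xi u\dH .
\end{equation}
Given a set of radii $I$ with positive measure, let $\eta_I(x):=|I\cap(|x|,\infty)|/|I|$. By \eqref{GN} in case I, and trivially in case II, there is $I_0\subset(R_0-1,R_0)$ with $|I_0|\ge1/2$ such that $\|u\|_{L^q(\partial B_r)}\le c\cM$ for $r\in I_0$. Thus $\zeta:=\eta_{I_0}$ equals one on $B_{R_0-1}$, and $\int|u|^q|D\zeta|^q\,dx\le c\cM^q$.

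Let $0\le\eta\le1$ be Lipschitz, with compact support in $B_{R_0-1}$. Let $w$ be a Sobolev map of finite energy near that support, with $(w-u)\otimes D\eta\in L^q$. For $\phi\in C^\infty_c(B_{R_0-1},\R^N)$ and $\delta\in(0,1)$, consider the variation
\[
\varphi:=\eta(w-u)+\phi-\delta\zeta^qu .
\]
For $0<t\le1/2$, on $\{\zeta>0\}$ we have the convex combination
\begin{gather*}
Du+tD\varphi=(1-t\eta-t\delta\zeta^q)Du+t\eta Dw+t\delta\zeta^qZ,\\
Z:=\frac{(w-u)\otimes D\eta+D\phi}{\delta}-\frac{q\,u\otimes D\zeta}{\zeta}.
\end{gather*}
Hence the quotients $[F(Du+tD\varphi)-F(Du)]/t$ are bounded from above by the integrable function $\eta F(Dw)+\zeta^qF(Z)$. They decrease to $\sigma\cdot D\varphi$ as $t\downarrow0$, and their integrals are nonnegative by minimality. Monotone convergence yields
\begin{equation}\label{EL}
\sigma\cdot D\varphi\in L^1,\qquad\int\sigma\cdot D\varphi\,dx\ge0 .
\end{equation}
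By \eqref{b2} and Young's inequality,
\[
\sigma\cdot D(\zeta^qu)\ge c^{-1}\zeta^q|\sigma|^{q'}-c-c|u|^q|D\zeta|^q .
\]
The choice $\eta=0$, $\phi=0$ therefore gives the estimate in \eqref{stress}, and shows that $\sigma\cdot D(\zeta^qu)\in L^1$. We can now let $\delta\to0$, so that \eqref{EL} holds for $\varphi=\eta(w-u)+\phi$. Taking $\eta=0$ gives $\dv\sigma=0$.

Next, let $\eta$ be supported in $B_{R_0-3}$, with $\tau_\xi u\otimes D\eta\in L^q$, and let $\phi=0$. We use \eqref{EL} first with $\eta$ and $w=u(\cdot+\xi)$, and then with $\eta(\cdot-\xi)$ and $w=u(\cdot-\xi)$. Translating the second inequality and adding, we get
\[
\int\eta\,\cQ_\xi\,dx\le-\int\tau_\xi\sigma\cdot(\tau_\xi u\otimes D\eta)\,dx .
\]
For $\eta=\eta_I$ this is \eqref{flux} averaged over $r\in I$. Here $I\Subset(0,R_0-3)$ can be any set of positive measure on which $\|\tau_\xi u\|_{L^q(\partial B_r)}$ is bounded. This norm is finite for almost every $r$, and \eqref{flux} follows.

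\subsection{Step 3: A first fractional estimate}
We say that an exponent $b$ is \emph{attained on $B_R$}, with $R\le R_0-4$, if
\begin{equation}\label{att}
\int_{B_R}\cQ_\xi\,dx\le c\cM^\kappa|\xi|^b\qquad\text{for all }|\xi|\le2 .
\end{equation}
Given $\xi$, Fubini's theorem provides $r\in(R_0-4,R_0-3)$ for which \eqref{flux} holds and
\[
\|\tau_\xi\sigma\|_{L^{q'}(\partial B_r)}\le c\cM^{q-1},\quad\|\tau_\xi u\|_{L^p(\partial B_r)}\le c\cM|\xi|,\quad\|\tau_\xi u\|_{W^{1,p}(\partial B_r)}\le c\cM .
\]
Then $\|\tau_\xi u\|_{L^q(\partial B_r)}\le c\cM|\xi|^{b_0}$. In case I this holds with $b_0=1-\vartheta$, by \eqref{GN}. In case II it holds with $b_0=p/q$, by interpolation with $L^\infty$. By \eqref{flux} and H\"older's inequality, the exponent $b_0>0$ is attained on $B_{R_0-4}$.

\subsection{Step 4: Removing affine maps from the flux}
Fix $|\xi|\le h\le1/20$. We introduce a measure $\pi_h$ on triples $(t,s,\ell)$. It is the sum of the counting measure on $\{0,1\}^2\times\{2^{-j}h:j\ge0\}$ and the image of the Lebesgue measure on $[0,1]$ under $t\mapsto(t,t,3h)$. Note that
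\begin{equation}\label{pi}
\int\ell^\alpha\,d\pi_h\le c(\alpha)h^\alpha\qquad\text{for every }\alpha>0 .
\end{equation}
For a nonnegative function $f=f(x,x',\ell)$ we write
\[
\cI_r[f]:=\int\!\!\int_{\partial B_r}f(y+t\xi,\,y+s\xi,\,\ell)\dH(y)\,d\pi_h(t,s,\ell).
\]
We claim that, for almost every $r<R_0-4$,
\begin{equation}\label{flux2}
\int_{B_r}\cQ_\xi\,dx\le c\,\cI_r\big[\,|\sigma(x)|\,\omega_\ell(x')\,\big].
\end{equation}
In \eqref{flux} we split $\tau_\xi u=\tau_\xi(u-u_h)+\psi$, where $\psi:=\tau_\xi u_h$. By the first inequality in \eqref{moll}, the contribution of $\tau_\xi(u-u_h)$ is controlled by the discrete part of $\pi_h$.

To treat $\psi$, suppose first that $\sigma$ is smooth, and denote its columns by $\sigma_i$. Let $A_{ik}(y):=\xi_k\sigma_i(y+t\xi)-\xi_i\sigma_k(y+t\xi)$. Since $\dv\sigma=0$, we have $\partial_t\sigma_i(y+t\xi)=\sum_k\partial_kA_{ik}$. Since $A$ is antisymmetric, the field with components $\sum_k\partial_k(A_{ik}\cdot\psi)$ is divergence free, and so it has no flux through $\partial B_r$. Therefore
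\[
\int_{\partial B_r}(\tau_\xi\sigma\,\bn)\cdot\psi\dH=-\int_0^1\!\!\int_{\partial B_r}\sum_{i,k}\bn_iA_{ik}\cdot\partial_k\psi\dH dt .
\]
By mollification, this identity holds for our $\sigma$ and almost every $r$. We have $|A|\le ch|\sigma(y+t\xi)|$. The second inequality in \eqref{moll} gives $|D\psi(y)|\le c\,\omega_{3h}(y+t\xi)/h$. Hence the contribution of $\psi$ is controlled by the continuous part of $\pi_h$, and \eqref{flux2} is proved.

\subsection{Step 5: A pointwise interpolation inequality}
Define
\[
\cD_\rho(x):=\fint_{B_\rho}\cQ_\xi(x)\,d\xi,\qquad \cT_\ell(x,x'):=\fint_{B_\ell(x')}|V(Du(y))-V(Du(x))|^2\,dy .
\]
The function $\cB(z_1,\cdot)$ is convex. Jensen's inequality and \eqref{b1} then give $\cB(Du(x),Du_\rho(x))\le c\cD_\rho(x)$. By \eqref{b2}, \eqref{b1} and \eqref{V} we obtain, for almost every $x$ and all $\rho\le1$,
\begin{align}
|\sigma(x)|^{q'}&\le c\big(\cD_\rho(x)+|Du_\rho(x)|^q+1\big),\label{A}\\
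|Du(x)|^p&\le c\big(\cD_\rho(x)+|Du_\rho(x)|^p+1\big).\label{B}
\end{align}

\begin{lemma}\label{key}
Let $b\in[0,2]$, and let $a,\theta,\eps$ be as in Step 1. Let $G,K\ge1$ and $0<\ell\le1$. Suppose that $x,x'$ are points at which \eqref{A}--\eqref{B} hold, and that
\begin{equation}\label{hyp}
\cD_\rho(y)\le G\rho^b,\qquad\fint_{B_\rho(y)}|u-(u)_{B_\rho(y)}|\le K\rho^{1-a}
\end{equation}
for $y\in\{x,x'\}$ and all $\rho\in[\ell,1]$. Then, with $\Phi(\ell):=\ell+\ell^{b/2+\eps}$,
\begin{equation}\label{keyest}
|\sigma(x)|\,\omega_\ell(x')\le cK^\kappa\Big(G\ell^{b+\eps}+\Phi(\ell)\sqrt{G\,\cT_\ell(x,x')}\Big).
\end{equation}
\end{lemma}

\begin{proof}
In this proof $\lesssim$ hides a factor $cK^\kappa$, and $\cT:=\cT_\ell(x,x')$. By \eqref{hyp},
\begin{equation}\label{cons}
\omega_\ell(x')\lesssim\ell^{1-a},\qquad|Du_\rho(x)|+|Du_\rho(x')|\lesssim\rho^{-a}\quad\text{for }\rho\in[\ell,1].
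\end{equation}
Define $\rho_*\in(0,1]$ by $G=\rho_*^{-b-aq}$. We distinguish three cases.

\emph{Case $\rho_*\le\ell$.} Here $G\ell^b\ge\ell^{-aq}$, and \eqref{A} with $\rho=\ell$ gives $|\sigma(x)|^{q'}\lesssim G\ell^b$. Thus
\[
|\sigma(x)|\,\omega_\ell(x')\lesssim G\ell^b\,(G\ell^b)^{-1/q}\,\ell^{1-a}\le G\ell^{b+1}\le G\ell^{b+\eps}.
\]
In the remaining two cases we can use \eqref{A} with $\rho=\rho_*$, which gives
\begin{equation}\label{sig}
1+|\sigma(x)|\lesssim\rho_*^{-a(q-1)}=G\rho_*^{a+b}.
\end{equation}

\emph{Case $\ell<\rho_*\le\ell^\theta$.} By \eqref{cons}, \eqref{sig} and \eqref{defeps},
\[
|\sigma(x)|\,\omega_\ell(x')\lesssim G\ell^{\theta(a+b)+1-a}=G\ell^{b+\eps}.
\]

\emph{Case $\rho_*>\ell^\theta$.} Now we use Poincar\'e's inequality in the form
\[
\omega_\ell(x')\le c\ell\fint_{B_\ell(x')}|Du(y)-Du(x)|\,dy .
\]
If $p\ge2$, then \eqref{b3} and \eqref{sig} give
\[
|\sigma(x)|\,\omega_\ell(x')\lesssim\ell\sqrt{\cT}\,\rho_*^{-a(q-p/2)} .
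\]
If $p<2$, then $\theta=(b+ap)/(b+aq)$. The radius $\rho_1:=\rho_*^{1/\theta}$ lies in $(\ell,1]$ and satisfies $G\rho_1^b=\rho_1^{-ap}$. By \eqref{B}, $|Du(x)|+|Du(x')|\lesssim\rho_1^{-a}$. By \eqref{b1} and \eqref{V}, also
\[
\fint_{B_\ell(x')}|Du|^p\,dy\lesssim1+|Du(x')|^p+\cD_\ell(x')\lesssim\rho_1^{-ap}.
\]
Since $2-p\le p$, \eqref{V} and H\"older's inequality yield $\omega_\ell(x')\lesssim\ell\sqrt{\cT}\rho_1^{-a(2-p)/2}$. Hence
\[
|\sigma(x)|\,\omega_\ell(x')\lesssim\ell\sqrt{\cT}\,\rho_*^{-a(q-1)-a(2-p)/(2\theta)} .
\]
Recalling that $\sqrt G=\rho_*^{-(b+aq)/2}$, for both ranges of $p$ we have found
\[
|\sigma(x)|\,\omega_\ell(x')\lesssim\ell\rho_*^{\chi}\sqrt{G\cT},\qquad\chi:=\frac b2-\frac{a(q-p)(b+2a)}{2(b+a\bar p)} .
\]
By \eqref{defeps}, $\theta\chi=\theta b/2-(1-\theta)(b+2a)/2=b/2+\eps-1$. Since $\ell^\theta<\rho_*\le1$, we conclude that $\ell\rho_*^\chi\le\ell\max\{1,\ell^{\theta\chi}\}\le\Phi(\ell)$.
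\end{proof}

\subsection{Step 6: Good spheres}
Suppose that $b'\in(0,2]$ is attained on $B_R$, with $R\ge6$, and let $0\le b<b'$. In this step and the next, $c$ also depends on $b'-b$. Define
\[
\Gamma:=1+\sum_{j\ge-1}2^{jb}\,\cD_{2^{-j}}\quad\text{on }B_R,\qquad\Gamma:=0\quad\text{elsewhere}.
\]
By \eqref{att} and Fubini's theorem,
\begin{equation}\label{Gamma}
\int\Gamma\,dx\le c\cM^\kappa,\qquad\cD_\rho\le c\,\Gamma\rho^b\quad\text{on }B_R\text{ for }0<\rho\le2 .
\end{equation}
For fixed $h\in(0,2]$, consider the bounded function
\[
Y(r):=\sup_{|\xi|\le h}\int_{B_r}\cQ_\xi\,dx,\qquad R-5\le r\le R-4 .
\]
Take $R-5\le r_1<r_2\le R-4$. From now on $K$ denotes any quantity of the form $c\cM^\kappa(r_2-r_1)^{-\kappa}$. Assume that $h<(r_2-r_1)/20$, fix $|\xi|\le h$, and let $J:=(r_1,(r_1+r_2)/2)$.

Put $G(x,x'):=c(\Gamma(x)+\Gamma(x'))$. By \eqref{Gamma} and \eqref{pi},
\[
\int_J\cI_r[\ell^{b+\eps}G]\,dr\le c\cM^\kappa h^{b+\eps},\qquad\int_J\cI_r[\Phi G]\,dr\le c\cM^\kappa\Phi(h).
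\]
On the support of $\pi_h$, the quantity $\cT_\ell(y+t\xi,y+s\xi)$ involves increments of $V(Du)$ of length at most $3h$. Splitting each into three equal increments and using \eqref{b1}, we also get
\[
\int_J\cI_r[\Phi\cT_\ell]\,dr\le c\,\Phi(h)Y(r_2).
\]
We apply Chebyshev's inequality to these three integrals. We also apply the weak $(1,1)$ bound for the one-dimensional maximal operator to the two functions $r\mapsto\int_{\partial B_r(t\xi)}\Gamma\dH$, $t\in\{0,1\}$. This provides $r\in J$ for which \eqref{flux2} holds, \eqref{A}--\eqref{B} hold at almost all the points involved in $\cI_r$, and
\begin{gather}
\cI_r[\ell^{b+\eps}G]\le Kh^{b+\eps},\qquad\cI_r[\Phi G]\le K\Phi(h),\qquad\cI_r[\Phi\cT_\ell]\le K\Phi(h)Y(r_2),\label{good1}\\
\int_{\{||x-t\xi|-r|<\rho\}}\Gamma\,dx\le K\rho\qquad\text{for all }\rho>0,\ t\in\{0,1\}.\label{good2}
\end{gather}

We check that \eqref{hyp} holds for the triples $(x,x',\ell)$ occurring in $\cI_r$. The first inequality follows from \eqref{Gamma}. The second is immediate in case II.

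In case I, let $y\in\{x,x'\}$ and $\rho\in[\ell,1]$. Either $y$ lies on $\partial B_r\cup\partial B_r(\xi)$, or $\ell=3h$ and $y$ is within distance $h$ of $\partial B_r$. In both situations \eqref{good2} gives $\int_{B_\rho(y)}\Gamma\,dx\le K\rho$. By \eqref{b1}, \eqref{Gamma} and \eqref{defa},
\[
\fint_{B_\rho(y)}|V(Du)-(V(Du))_{B_\rho(y)}|^2\le c\fint_{B_\rho(y)}\cD_{2\rho}\le K\rho^{b+1-n}\le K\rho^{-ap}.
\]
We sum these oscillation bounds over dyadic radii, starting from radius one. Since $a\ge1/q$, this gives $\fint_{B_\rho(y)}|V(Du)|^2\le K\rho^{-ap}$ for all $\rho\in[\ell,1]$. The second inequality in \eqref{hyp} now follows from \eqref{V} and Poincar\'e's inequality.

\subsection{Step 7: Improvement of the exponent}
We insert \eqref{keyest} in \eqref{flux2}. The Cauchy--Schwarz inequality and \eqref{good1} give
\begin{align*}
\int_{B_{r_1}}\cQ_\xi\,dx&\le K\,\cI_r[\ell^{b+\eps}G]+K\,\cI_r[\Phi G]^{1/2}\,\cI_r[\Phi\cT_\ell]^{1/2}\\
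&\le Kh^{b+\eps}+K\Phi(h)Y(r_2)^{1/2}.
\end{align*}
The right-hand side does not depend on $\xi$. By Young's inequality,
\[
Y(r_1)\le\frac12Y(r_2)+\frac{c\cM^\kappa}{(r_2-r_1)^\kappa}\,h^{\min\{2,b+\eps\}} .
\]
This was obtained for $h<(r_2-r_1)/20$. For the remaining values of $h$ it is trivial, because $Y\le c\cM^\kappa$. Lemma \ref{iter} now shows that
\begin{equation}\label{improve}
\min\{2,b+\eps(b)\}\ \text{ is attained on }B_{R-5}.
\end{equation}

\subsection{Step 8: Proof of Theorem \ref{t1}}
We use \eqref{improve} with $b=\max\{b'-\eps_0/2,0\}$. It follows that if $b'$ is attained on $B_R$, then $\min\{2,b'+\eps_0/2\}$ is attained on $B_{R-5}$. We start from Step 3. By the choice of $R_0$, after at most $\lceil4/\eps_0\rceil$ iterations the exponent $2$ is attained on $B_2$. By \eqref{b1} and the characterization of $W^{1,2}$ by difference quotients,
\begin{equation}\label{final}
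\|V(Du)\|_{W^{1,2}(B_1)}\le c\cM^\kappa .
\end{equation}
In case I we have $(n-2)q\le np$, so that $W^{1,2}(B_1)$ embeds into $L^{2q/p}(B_1)$. Hence $\|Du\|_{L^q(B_1)}\le c\cM^\kappa$. Moreover, $\cM\le c(1+\mathcal F(u,B_{R_0}))^{1/p}$ by Poincar\'e's inequality. To obtain \eqref{est}, we rescale these estimates to balls of radius $s=(r-\varrho)/R_0$ centred in $B_\varrho$, and cover $B_\varrho$ with at most $cs^{-n}$ of them.

\subsection{Step 9: Proof of Theorem \ref{t3}}
The derivation of \eqref{final} also applies in case II, and gives $V(Du)\in W^{1,2}_{\loc}$. Fix $b<2$. As the exponent $2$ is attained on $B_2$, the function $\Gamma$ defined in Step 6 is integrable on $B_2$. We use \eqref{B} with $\rho=\Gamma(x)^{-1/(b+ap)}$, together with $|Du_\rho|\le c\cM\rho^{-a}$. This yields $|Du|^{p+b/a}\le c\cM^\kappa\Gamma$ on $B_2$. Since $a=1-\gamma$ and $b<2$ is arbitrary, the proof is complete.

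\section{More on the gap: proof of Theorem \ref{t2}}
\subsection{A divergence free stress}
Let $0<ap<n-2$, let $\beta:=a(p-1)$, and let $u$ be the map in \eqref{example}. For $x,y\in\R^n\setminus\{0\}$ put $\hat x=x/|x|$, $\hat y=y/|y|$, $t=\hat x\cdot\hat y$ and $w=1-t^2$. For $m\in\{0,1\}$ define $g_m:=|x|^{-\beta}|y|^{-a}w^m$ and
\begin{align*}
X_m(x,y)&:=(n-1-\beta)\,g_m\,y-(y\cdot D_xg_m)\,x\\
&\phantom{:}=|x|^{-\beta}|y|^{1-a}w^m\big[(n-1-\beta)\hat y+(\beta+2m)\,t\,\hat x\big].
\end{align*}
The function $y\cdot D_xg_m$ is homogeneous of degree $-\beta-1$ in $x$, so the first expression gives $\dv_xX_m=0$. For $|x|=|y|=1$ we have $x\cdot D_yt=w$, and the second expression gives
\begin{align*}
\dv_yX_m&=(n-1-\beta)(n-a)w^m+(\beta+2m)w^m\big[(1-a-2m)t^2+w\big]\\
&=(n-1+2m)(n-ap-2m)\,w^m+(a+2m)(\beta+2m)\,w^{m+1}.
\end{align*}
Because $ap<n-2$, we can choose $\lambda>0$ with $\lambda(n+1)(n-2-ap)>a\beta$. Let
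\[
X:=\frac{X_0-\lambda X_1}{(n-1)(n-ap)} .
\]
On unit vectors, $\dv_yX=1-\delta_1w-\delta_2w^2$ with $\delta_1,\delta_2>0$.

Each component of $|y|^{2+a}X(x,y)$ is a cubic form in $y$. Hence there is a unique matrix $\sigma(x)\in\R^{N\times n}$, whose columns $\sigma_i(x)$ are symmetric $3$-tensors, such that $X_i(x,y)=\sigma_i(x)\cdot u(y)$ for all $y$. The field $\sigma$ is even, homogeneous of degree $-\beta$, and smooth and divergence free away from the origin. Since $\beta<n-1$, it is weakly divergence free in $\R^n$. Moreover, $\sigma(x)\cdot Du(y)=\dv_yX(x,y)$, so that
\begin{equation}\label{two}
\sigma(x)\cdot Du(x)=1,\qquad\sigma(x)\cdot Du(y)\le1-\delta_1w\qquad\text{for }|x|=|y|=1 .
\end{equation}
As $Du$ is even and smooth on the unit sphere, we also have $|Du(x)-Du(y)|^2\le Cw$ there.

\subsection{Construction of the integrand}
Let $\Sigma:=Du(\partial B_1)$, which by \eqref{two} does not contain the origin. Take $\epsilon>0$ such that $\epsilon C\le\delta_1/2$ and $\epsilon\max_{z\in\Sigma}|z|^2<1$. Define
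\[
g(z):=\max_{|x|=1}\big\{\sigma(x)\cdot z+\epsilon|z-Du(x)|^2\big\}.
\]
Then $g-\epsilon|\cdot|^2$ is convex and $g(0)<1$. For $z=Du(y)\in\Sigma$, the expression in braces is even in $x$, is at most $1-\delta_1w/2$, and equals one at $x=\pm y$. Its maximum is thus nondegenerate and unique up to sign. By the implicit function theorem, $g$ is smooth in an open neighbourhood $U$ of $\Sigma$, and
\[
g(Du(y))=1,\qquad\partial g(Du(y))=\sigma(y)\qquad\text{for }|y|=1 .
\]
Let $\eta\in C^\infty_c(U)$ be equal to one near $\Sigma$. Let $g^\delta$ be a mollification of $g$, and put $\tilde g:=g^\delta+\eta(g-g^\delta)$. The last term tends to zero in $C^2$ as $\delta\to0$. For small $\delta$, the function $\tilde g$ is therefore smooth, coincides with $g$ near $\Sigma$, and satisfies $\partial^2\tilde g\ge\epsilon\,\mathrm{Id}$ and $\tilde g(0)<1$.

The set $\{\tilde g\le1\}$ is a smooth convex body with positive principal curvatures, and it contains the origin in its interior. Let $\|\cdot\|$ be its Minkowski functional and let $F_0:=\|\cdot\|^p/p$. Then $F_0$ is $p$-homogeneous, smooth away from the origin, and $\partial^2F_0(z)\approx|z|^{p-2}\,\mathrm{Id}$. For $|y|=1$, the matrix $\partial F_0(Du(y))$ is parallel to $\sigma(y)$, and both have scalar product one with $Du(y)$. Hence they coincide, and by homogeneity $\partial F_0(Du)=\sigma$ on $\R^n\setminus\{0\}$.

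On $B_1$ we have $|Du|\approx|x|^{-a}$, so $Du$ stays away from the origin. By the same cutoff argument, we can replace $F_0$ by a mollification in a small ball around $z=0$, keeping the Hessian positive definite. After adding a constant, we obtain a smooth integrand $F$ with the bounds stated in Theorem \ref{t2}(i), and with $\partial F(Du)=\sigma$ in $B_1$.

Since $ap<n$, we have $u\in W^{1,p}(B_1)$ and $\sigma\in L^{p'}(B_1)$. Thus $\int\sigma\cdot D\varphi\,dx=0$ for every compactly supported $\varphi\in W^{1,p}$, and $u$ is a minimizer by convexity. Finally, $Du\notin L^q_{\loc}(B_1)$ when $aq\ge n$. Such a choice of $a<(n-2)/p$ is possible if $(n-2)q>np$. This proves (i).

\begin{remark}
The upper growth $|z|^q$ can be made to occur in the example. Let $\Pi$ be the orthogonal projection whose kernel consists of the matrices with symmetric $3$-tensors as columns. Then $\Pi Du=0$, so $u$ also minimizes the functional with integrand $F(z)+(1+|\Pi z|^2)^{q/2}$.
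\end{remark}

\subsection{The second bound}
Under the assumptions of (ii) we can choose $s\in(p,q]$ with $1/p-1/s$ slightly larger than $1/(n-1)$, in such a way that
\begin{equation}\label{s}
\frac{ps}{s-p}<n-1\le\frac{s^2}{s-p}.
\end{equation}
Write $x=(x',x_n)$, and let $\Omega=\{|x'|<1,\ 1<x_n<2\}$ and $\alpha=p/(s-p)$. Following \cite{M2}, consider
\[
u(x)=A\,x_n^{\alpha+1}|x'|^{-\alpha},\qquad\sigma=\big(|D'u|^{p-2}D'u,\ (\partial_nu)^{s-1}\big),\qquad A>0 .
\]
Put $k:=(\alpha+1)(p-1)=\alpha(s-1)-1$. The first inequality in \eqref{s} gives $k<n-2$. Away from the axis,
\[
\dv\sigma=\big[(k+1)(A(\alpha+1))^{s-1}-(n-2-k)(A\alpha)^{p-1}\big]\,x_n^k|x'|^{-k-1},
\]
which vanishes for a suitable $A>0$. Since $k<n-2$, the equation $\dv\sigma=0$ then holds weakly in $\Omega$. By \eqref{s}, $D'u\in L^p(\Omega)$ and $\partial_nu\in L^s(\Omega)$, whereas $Du\notin L^s_{\loc}(\Omega)$.

We have $\partial_nu\ge A$ in $\Omega$. Choose a smooth positive function $f$ on $\R$ such that $f''>0$ and $f'(t)=|t|^{s-2}t$ for $|t|\ge A$. Since $p\le2$, the integrand $F(z)=|z'|^p/p+f(z_n)$ satisfies \eqref{ass} with $\mu=1$, and $\partial F(Du)=\sigma$. Every compactly supported variation $\varphi$ with finite energy has $D'\varphi\in L^p$ and $\partial_n\varphi\in L^s$. Mollifying $\varphi$ gives $\int\sigma\cdot D\varphi\,dx=0$. By convexity $u$ is a minimizer, and $u\notin W^{1,q}_{\loc}(\Omega)$ because $q\ge s$. This proves (ii).

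\begin{thebibliography}{99}
\bibitem{BS} P.~Bella, M.~Sch\"affner, On the regularity of minimizers for scalar integral functionals with $(p,q)$-growth. \emph{Anal. PDE} 13 (2020), 2241--2257.
\bibitem{BF} M.~Bildhauer, M.~Fuchs, Twodimensional anisotropic variational problems. \emph{Calc. Var. PDE} 16 (2003), 177--186.
\bibitem{CKP1} M.~Carozza, J.~Kristensen, A.~Passarelli di Napoli, Higher differentiability of minimizers of convex variational integrals. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28 (2011), 395--411.
\bibitem{CKP2} M.~Carozza, J.~Kristensen, A.~Passarelli di Napoli, Regularity of minimizers of autonomous convex variational integrals. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 13 (2014), 1065--1089.
\bibitem{CKP3} M.~Carozza, J.~Kristensen, A.~Passarelli di Napoli, On the validity of the Euler--Lagrange system. \emph{Commun. Pure Appl. Anal.} 14 (2015), 51--62.
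\bibitem{DKK} C.~De Filippis, L.~Koch, J.~Kristensen, Quantified Legendreness and the regularity of minima. \emph{Arch. Ration. Mech. Anal.} 248 (2024); arXiv:2312.14659.
\bibitem{DM} C.~De Filippis, G.~Mingione, Interpolative gap bounds for nonautonomous integrals. \emph{Anal. Math. Phys.} 11 (2021).
\bibitem{ELM1} L.~Esposito, F.~Leonetti, G.~Mingione, Higher integrability for minimizers of integral functionals with $(p,q)$ growth. \emph{J. Differential Equations} 157 (1999), 414--438.
\bibitem{ELM2} L.~Esposito, F.~Leonetti, G.~Mingione, Sharp regularity for functionals with $(p,q)$ growth. \emph{J. Differential Equations} 204 (2004), 5--55.
\bibitem{FM} I.~Fonseca, J.~Mal\'y, Relaxation of multiple integrals below the growth exponent. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 14 (1997), 309--338.
\bibitem{Gh} M.~Ghomi, Strictly convex submanifolds and hypersurfaces of positive curvature. \emph{J. Differential Geom.} 57 (2001), 239--271.
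\bibitem{Gia} M.~Giaquinta, Growth conditions and regularity, a counterexample. \emph{Manuscripta Math.} 59 (1987), 245--248.
\bibitem{Giu} E.~Giusti, \emph{Direct Methods in the Calculus of Variations}. World Scientific, 2003.
\bibitem{He} L.~I.~Hedberg, On certain convolution inequalities. \emph{Proc. Amer. Math. Soc.} 36 (1972), 505--510.
\bibitem{HS} J.~Hirsch, M.~Sch\"affner, Growth conditions and regularity, an optimal local boundedness result. \emph{Commun. Contemp. Math.} 23 (2021); arXiv:1911.12822.
\bibitem{Ho} M.-C.~Hong, Some remarks on the minimizers of variational integrals with non standard growth conditions. \emph{Boll. Un. Mat. Ital. A (7)} 6 (1992), 91--101.
\bibitem{M1} P.~Marcellini, Regularity of minimizers of integrals of the calculus of variations with non standard growth conditions. \emph{Arch. Ration. Mech. Anal.} 105 (1989), 267--284.
\bibitem{M2} P.~Marcellini, Regularity and existence of solutions of elliptic equations with $p,q$-growth conditions. \emph{J. Differential Equations} 90 (1991), 1--30.
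\bibitem{MS} C.~Mooney, O.~Savin, Some singular minimizers in low dimensions in the calculus of variations. \emph{Arch. Ration. Mech. Anal.} 221 (2016), 1--22.
\bibitem{S1} M.~Sch\"affner, Higher integrability for variational integrals with non-standard growth. \emph{Calc. Var. PDE} 60 (2021).
\bibitem{S2} M.~Sch\"affner, Lipschitz bounds for nonuniformly elliptic integral functionals in the plane. arXiv:2402.06252.
\bibitem{SY} V.~\v Sver\'ak, X.~Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals. \emph{Proc. Natl. Acad. Sci. USA} 99 (2002), 15269--15276.
\end{thebibliography}

\end{document}
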